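\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\MST}{\operatorname{MST}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\drop}{\operatorname{drop}}
\newcommand{\opt}{\operatorname{opt}}

\title{Dynamic Light Spanners and Traveling Salesman Tours\\ in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an edge-weighted graph that undergoes edge insertions and deletions and always excludes $K_h$ as a minor. We maintain a $(1+\eps)$-spanner of $G$ of lightness $O_h(\eps^{-2}\log\frac1\eps)$ in $O_{h,\eps}(\log^4 n)$ amortized time per update. We then use it to maintain a $(1+\eps)$-approximation of the length of an optimal traveling salesman tour of $G$ in $O_{h,\eps}(\log^{12}n)$ amortized time; a tour is reported on request. Both algorithms are deterministic, and their running times do not depend on the aspect ratio. To our knowledge, neither problem had an algorithm with sublinear update time, even for planar graphs. In general graphs, the same construction maintains stretch $(2k-1)(1+\eps)$ and lightness $O_\eps(n^{1/k})$, with recourse that is optimal up to logarithmic factors under the girth conjecture.
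\end{abstract}

\section{Introduction}
Let $G$ be an $n$-vertex graph with nonnegative edge weights $w$ and shortest-path metric $\delta_G$. A subgraph $H$ is a \emph{$t$-spanner} if $\delta_H(u,v)\le t\cdot\delta_G(u,v)$ for all $u,v$. Its \emph{lightness} is $w(H)/\mst(G)$, where $\mst(G)$ is the weight of a minimum spanning forest. A central use of light spanners is the \emph{traveling salesman problem} (TSP), which asks for a shortest closed walk through all vertices. On a $(1+\eps)$-spanner of constant lightness, an error proportional to the weight of the whole graph is also proportional to the optimum.

\paragraph{Minor-free graphs.}
Planar graphs have $(1+\eps)$-spanners of lightness $O(1/\eps)$~\cite{ADDJS}. This led to an approximation scheme for weighted planar TSP~\cite{AGKKW}, and later to Klein's linear-time scheme~\cite{Klein}. Borradaile, Le and Wulff-Nilsen~\cite{BLW} proved constant lightness for $K_h$-minor-free graphs. Together with the contraction decomposition of Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK}, this gives an efficient approximation scheme for TSP in those graphs. Le and Solomon~\cite{LS} showed that the right lightness bound is $\tilde\Theta(h/\eps+1/\eps^2)$ for $h\ge6$. All of these results are static.

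\paragraph{Dynamic light spanners.}
Eppstein and Khodabandeh~\cite{EK} maintained a light spanner of a Euclidean point set with small \emph{recourse}, that is, with few edge changes per update. Bhore, Conroy and Filtser~\cite{BCF} gave the first fast algorithm. It handles point updates in doubling dimension $d$ in time $(\eps^{-1}\log\Phi)^{O(d)}$, where $\Phi$ is the aspect ratio. Their method relies on the packing bound of a fixed ambient metric, and they point out that the techniques for dynamic graph spanners do not readily control lightness. Under edge updates the metric itself changes, and even planar graphs satisfy no packing bound.

\begin{question}\label{q:main}
Can a light spanner of a graph be maintained under edge updates in polylogarithmic time? Can the approximation schemes for TSP that are built on light spanners be maintained as well?
\end{question}

\subsection{Our Contribution}
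We answer both parts for every proper minor-closed class. Throughout, $\eps\in(0,\frac12)$, and $\sigma=O(h\sqrt{\log h})$ bounds the edge density of $K_h$-minor-free graphs.

\begin{theorem}\label{thm:spanner}
Let $G$ be a weighted graph that undergoes edge insertions and deletions and is $K_h$-minor-free at all times. A deterministic algorithm maintains a $(1+\eps)$-spanner of $G$ of lightness $O(\sigma\eps^{-2}\log\frac1\eps)$ in amortized update time $\sigma\eps^{-O(1)}\log^4n$.
\end{theorem}

For fixed $h\ge 6$, this lightness is within a factor $O(\log\frac1\eps)$ of the static lower bound of~\cite{LS}.

\begin{theorem}\label{thm:tsp}
In the same setting, a deterministic algorithm maintains a number between the optimal tour length $\opt(G)$ and $(1+\eps)\opt(G)$ in amortized update time $O_{h,\eps}(\log^{12}n)$. On request, it outputs a tour of at most this length in time $O_{h,\eps}(n\log^{O(1)}n)$.
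\end{theorem}

The best ratio previously available in polylogarithmic time is, to our knowledge, the ratio $2$ given by a dynamic minimum spanning tree~\cite{HLT}. The tour cannot be kept as an explicit list of edge multiplicities. On a long unit-weight cycle, a $(1+\eps)$-approximate tour uses every edge an odd number of times, and after one deletion it uses every edge an even number of times.

Our bound on lightness uses the excluded minor only through sparsity. It therefore extends to all graphs, where the resulting trade-off matches the static one~\cite{CW,LS} for fixed $\eps$.

\begin{theorem}\label{thm:general}
Let $k\ge1$ and $\Phi\ge 2$. In any graph with weights in $[1,\Phi]$, a $(2k-1)(1+\eps)$-spanner of lightness $O(n^{1/k}\eps^{-3}\log\frac1\eps)$ can be maintained deterministically in polynomial time, with amortized recourse $\eps^{-O(1)}n^{1/k}\log^2n\log\Phi$. Under the Erd\H{o}s girth conjecture, stretch below $2k+1$ and lightness below $n^2$ require amortized recourse $\Omega_k(n^{1/k})$.
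\end{theorem}

\paragraph{Techniques.}
For the spanner we use cluster hierarchies with a diameter potential, as introduced for static graphs in~\cite{CW,BLW,LS}. Lemma~\ref{lem:merge} is a version of their clustering step, designed to survive deletions. Its clusters are trees, and it discards an edge only if an unbranched path replaces it. One deletion then disturbs $O(1/\eps)$ clusters per level. We index the levels by their number of clusters rather than by scale, which removes the aspect ratio, and we rebuild them periodically in the manner of~\cite{BS}. The potential changes slowly under updates, so it still telescopes across levels built at different times.

For TSP we shrink the spanner to constant size in $O(\log n)$ rounds. Each round contracts some edges, as in~\cite{Klein}, and then replaces small two-terminal pieces by single edges without error, as in protrusion replacement~\cite{Meta}. The difficulty is that the errors of all rounds must add up to a small \emph{constant} fraction of the total weight. We bound the error of a round by the scale at which the graph stops containing a fat star with a given number of leaves. The key fact is that these bounds are summable over all sizes (Lemma~\ref{lem:sum}). That graphs without fat stars look like subdivisions of small graphs is due to Georgakopoulos and Papasoglu~\cite{GP}; we use a quantitative form based on leafy spanning trees~\cite{KW}. The graph minor structure theorem is not needed.

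\subsection{Related Work}
\paragraph{Dynamic graph spanners.} Work on dynamic spanners of graphs has concentrated on the number of edges; see~\cite{BKS,BSS,CP}. The proof of Theorem~\ref{thm:general} borrows from~\cite{BSS} the idea of keeping a maximal subgraph of high girth under deletions.

\paragraph{Dynamic approximation schemes.} Korhonen, Nadara, Pilipczuk and Soko{\l}owski~\cite{KNPS} made Baker's technique dynamic on apex-minor-free graphs, with $n^{o(1)}$ update time for weighted independent set. Approximate distances in dynamic planar graphs can also be maintained in $n^{o(1)}$ time~\cite{FGPP}. Chan, Goranci, Jiang, Wang and Xue~\cite{CGJWX} gave a randomized dynamic scheme for Euclidean Steiner tree. Our theorems concern graphs under edge updates, and do not imply the results on point sets in~\cite{BCF,CGJWX}.

\section{Clusterings and savings}\label{sec:clusters}
\paragraph{Preliminaries.}
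Arithmetic on weights takes unit time. Ties are broken by a fixed order, and a reinserted edge counts as a new edge. Amortized cost $c$ means that initialization and the first $t$ updates cost $O((n+t)c)$ in total. We use three known results.
\begin{itemize}
\item A simple $K_h$-minor-free graph on $N$ vertices has at most $\sigma N$ edges~\cite{Kos,Tho}.
\item For fixed $h$, one can find in linear time $O_h(N^{2/3})$ vertices of such a graph whose removal leaves components with at most $2N/3$ vertices~\cite{RW}.
\item A minimum spanning forest can be maintained deterministically in $O(\log^4n)$ amortized time~\cite{HLT}. Euler-tour trees~\cite{HK} store a forest under links and cuts. In $O(\log n)$ time they find the tree of a vertex, sum values over a tree, or report its next marked vertex.
\end{itemize}

We may assume that $G$ is always connected. To arrange this, add a new vertex with a zero-weight edge to one vertex of each component. Each update becomes at most two updates, of which we perform the insertion first. The new edges are bridges, so they affect neither $\mst(G)$ nor distances inside a component. The parameter $h$ grows by one.

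Let $\cc(\cdot)$ count connected components, and let $G_{\le s}$ consist of the edges of weight at most $s$. Define
\begin{equation}\label{eq:M}
M(r)=M_G(r):=\sum_{e\in\MST(G)}\min\{w(e),r\}=\int_0^r(\cc(G_{\le s})-1)\,ds .
\end{equation}
One update changes $M(r)$ by at most $r$.

\subsection{Clusterings}
A \emph{clustering} is a forest $C\subseteq G$ on all the vertices. Each of its trees $x$, called a \emph{cluster}, has a \emph{label} $\phi(x)$ that is at least the weighted diameter of the tree. The \emph{trivial} clustering has no edges and zero labels. When an edge of $C$ is deleted from $G$, its cluster splits and both parts keep the label.

The nodes of the quotient $G/C$ are the clusters. Between two adjacent clusters, $G/C$ keeps only the lightest edge. The \emph{length} of a path in $G/C$ is the sum of its edge weights and of the labels of all its nodes. For a subtree $X$ of $G/C$, let $\diam(X)$ be the largest length of a path in $X$. To \emph{merge} $X$ is to add its edges to $C$ and give the new cluster the label $\diam(X)$.

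Let $F=\MST(G/C)$, and note that $F\subseteq\MST(G)$. Root $F$. Let $p(x)$ be the weight of the parent edge of $x$, with $p=0$ at the root, and put $\mass(x)=\phi(x)+p(x)$. The \emph{saving} of $C$ is
\[
D(C):=\mst(G)-\mst(G/C)-\sum_x\phi(x)=\mst(G)-\sum_x\mass(x).
\]
It is at most $\mst(G)$, and it is zero for the trivial clustering.

\begin{lemma}\label{lem:robust}
Suppose that all labels are at most $s$. Then one update changes $D(C)$ by at most $3s$, and $\sum_x(\phi(x)+\min\{p(x),s\})=M(s)-D(C)$.
\end{lemma}
\begin{proof}
All edges of $C$ weigh at most $s$. Hence \eqref{eq:M} gives
\[
\mst(G)-\mst(G/C)=\int_0^s\big(\cc(G_{\le t})-\cc(G_{\le t}\cup C)\big)\,dt=M_G(s)-M_{G/C}(s),
\]
which is the identity. An update changes each count of components by at most one, and adds at most one label.
\end{proof}

For a subtree $X$ of $G/C$, let its \emph{top} be a node of $X$ of least depth in $F$. Put
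\[
\gain(X):=\sum_{x\in X}\mass(x)-p(\text{top of }X)-\diam(X).
\]
Every edge of $F$ inside $X$ is the parent edge of a node other than the top. So $\gain(X)+\diam(X)$ is at least the sum of the labels in $X$ and the weights of the $F$-edges inside $X$. In particular, subtrees of $F$ have nonnegative gain.

\begin{lemma}\label{lem:gain}
Merging disjoint subtrees increases $D(C)$ by at least the sum of their gains.
\end{lemma}
\begin{proof}
For each new node, including the unmerged ones, keep the parent edge of its top. This edge leads to a new node whose top has smaller depth. The kept edges therefore connect the new quotient, and their weight bounds its minimum spanning tree.
\end{proof}

Call $C$ \emph{$\rho$-regular} if all labels are at most $3\rho$ and every node other than the root has mass greater than $\rho$.

\begin{lemma}[Coarsening]\label{lem:coarsen}
If all labels are at most $\rho$, then we can make $C$ $\rho$-regular, without decreasing $D(C)$, by merging subtrees of $F$. Given $F$, this takes linear time.
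\end{lemma}
\begin{proof}
Process $F$ from the leaves up. Let $a(x)$ be the largest length of a path that descends from $x$ along uncut edges. Cut the parent edge of $x$ if $a(x)+p(x)>\rho$. Merge the resulting subtrees. A path in one of them consists of a node and two branches, each contributing at most $\rho$. The cut edges form the new minimum spanning tree, and a new non-root node with top $x$ has mass at least $a(x)+p(x)>\rho$.
\end{proof}

\subsection{Few clusters are active}
Let $C$ be $\rho$-regular with $\rho>0$, and let $r=\kappa\rho$ with $\kappa\ge7$. Let $\Gamma$ and $F_r$ consist of the edges of weight at most $r$ in $G/C$ and in $F$, respectively. They have the same components; let $b$ be their number. Thus $b-1$ edges of $F$ are heavier than $r$. A path of $F$ of length $t$ has at most $t/\rho$ edges, because each of them is the parent edge of a different node on the path.

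\begin{definition}
A node is \emph{plain} if it has degree two in $F_r$. An edge $xy$ of $\Gamma$ is \emph{covered} if the $F_r$-path from $x$ to $y$ consists of plain nodes and has length at most $w(xy)+7\rho\le 2r$. A node is \emph{active} if it is not plain, or if it is an end of an uncovered edge.
\end{definition}

\begin{lemma}\label{lem:merge}
In time $O(\kappa|\Gamma|\log n)$ we can find the active nodes and a family of disjoint subtrees of $\Gamma$, each of diameter at most $161r$, with the following properties. Their total gain $\gamma$ is nonnegative, they contain at most $2\gamma/\rho$ edges outside $F$, and the number of active nodes is $O(\kappa(\gamma/\rho+b))$.
\end{lemma}
\begin{proof}
Covered edges are recognized by prefix sums along the paths of plain nodes. We construct two families, with gains $\gamma_1$ and $\gamma_2$, and return the one with the larger gain.

\medskip\noindent\textbf{The first family pays for nodes that are not plain.}
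Let $c(x)$ be the number of children of $x$ in $F_r$, and let $z$ nodes be childless. Then $\sum_x(c(x)-1)^+=z-b$, and at most $2z+b$ nodes are not plain. Choose $i$ so that the nodes of depth $i+2\pmod4$ contribute at least a quarter of this sum. Cut $F_r$ above every node of depth $i\pmod 4$. The resulting subtrees have diameter at most $6r+21\rho\le9r$.

Consider one such subtree $X$ and a longest path in it. Let $s$ be the contribution to the sum from its nodes of depth $i+2\pmod 4$. Every node off the path, other than the top, adds its mass to $\gain(X)$. At least $s$ children of these nodes are off the path, unless the path consists of one of these nodes $x$ and two of its children. In that case $s-1$ children are off the path. So is the parent of $x$, which is a non-top node of $X$ unless $X$ contains the root of a component of $F_r$. Hence $\gamma_1\ge\rho((z-b)/4-b)$, and $O(\gamma_1/\rho+b)$ nodes are not plain.

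\medskip\noindent\textbf{The second family pays for uncovered edges.}
Let $U$ be the set of ends of uncovered edges. Give each edge $e$ of $\Gamma$ the integer \emph{span} $\lceil w(e)/\rho\rceil+3$. Greedily choose a maximal set $N\subseteq U$ with pairwise span distances greater than $80\kappa$. The span distance of a node to $N$, truncated at $80\kappa$, decreases $O(\kappa)$ times, which gives the running time. Grow a shortest-path forest from $N$ to radius $80\kappa$, and call its trees \emph{cells}. The cells cover $U$. The cell of $x\in N$ contains all nodes within span $40\kappa$ of $x$, and has diameter at most $160r+3\rho\le161r$.

A cell with $s\ge400\kappa$ nodes has gain at least $(s-1)\rho-161r\ge s\rho/2$. We put it in the family. We claim that every smaller cell contains either a node that is not plain, or a subtree of gain at least $\rho$ with one edge outside $F$. In the latter case we put that subtree in the family.

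Let $x$ be the center of the cell, let $xy$ be an uncovered edge, and let $Q$ be the $F_r$-path from $x$ to $y$. We grow three legs in $F_r$, and stop if $x$, $y$ or a node that we meet is not plain. The length of a leg does not count the label of its starting node, so each step adds at most $r+3\rho\le2r$.
\begin{itemize}
\item Two legs leave $x$ and $y$ away from $Q$, and end when their lengths reach $4r$.
\item The third leaves $x$ along $Q$, and ends when its length reaches $2r$ or the next node is $y$.
\end{itemize}
With its starting label, each leg has length at most $7r$, hence span at most $35\kappa$. So every node we meet lies in the cell.

Suppose that all these nodes are plain, and let $X$ consist of the legs and the edge $xy$. The third leg is shorter than $4r$, so a longest path of $X$ consists of the first two legs and $xy$. If the third leg has length at least $2r$, then $\gain(X)\ge2r-w(xy)\ge\rho$. Otherwise all nodes of $Q$ lie in $X$. They are plain and $xy$ is uncovered, so $Q$ has length greater than $w(xy)+7\rho$. All edges of $Q$ are $F$-edges inside $X$, so $\gain(X)>7\rho-\phi(x)-\phi(y)\ge\rho$. This proves the claim.

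It follows that $|U|\le2\gamma_2/\rho+400\kappa\big(\gamma_2/\rho+O(\gamma_1/\rho+b)\big)$. Each chosen subtree $X$ has at most $2\gain(X)/\rho$ edges outside $F$.
\end{proof}

\section{Light Spanner under Edge Updates}\label{sec:spanner}
This section defines the spanner and bounds its stretch and weight. Section~\ref{sec:fast} bounds the update time.

\subsection{Rebuilding and repairing}
Let $J=\lceil\log_2n\rceil$, and let $L$ be the least power of two with $L\ge\max\{8,J\}$. Let $q=O(\log\frac1\eps)$ be the least integer with $161(2/3)^{q-1}\le\eps/7$. Each \emph{level} $0\le j<J$ has a threshold $r_j$ and two clusterings $A_j\subseteq B_j$. For $j\ge J$, let $r_j=0$ and let $B_j$ be trivial.

Initially we build all levels, in decreasing order of $j$. After the $t$-th update, we first repair all levels. We then rebuild, in decreasing order, each level $j$ such that $\max\{1,2^j/L\}$ divides $t$. Thus a level is never rebuilt without the levels of smaller index. Once an update has been processed, the number $u_j$ of updates since level $j$ was built is at most $2^j/L$.

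\medskip\noindent\textsc{Rebuild}$(j)$:
\begin{enumerate}
\item Let $r_j$ be the largest $r\ge0$ with $M(r)\ge2^jr$. Put $\rho_j=\eps r_{j+1}/7$.
\item Let $T_j$ be the set of edges of weight at most $r_j$ in $\MST(G/B_{j+q})$. Obtain a $\rho_j$-regular clustering $A_j$ from $B_{j+q}$ by Lemma~\ref{lem:coarsen}. Its clusters at this moment are the \emph{nodes} of the level.
\item If $0<r_j\le4r_{j+1}$, the level is \emph{narrow}. Apply Lemma~\ref{lem:merge} to $A_j$ with $r=r_j$, and merge the subtrees to obtain $B_j$. Write $\gamma_j,b_j$ for $\gamma,b$.
\item Otherwise the level is \emph{wide}. Put $B_j=A_j$ and $\gamma_j=0$, and declare all nodes active.
\end{enumerate}

\noindent\textsc{Repair}$(j)$, after the deletion of an edge $uv$: Remove $uv$ from $A_j$ and $B_j$. If the level is narrow, activate the nodes containing $u$ and $v$. Also activate every node joined to one of them by an $F_{r_j}$-path of plain nodes of length at most $2r_j$. Here $F_{r_j}$ is the forest from the last rebuild. Insertions need no repair.

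\medskip
A current cluster of $A_j$ is \emph{active} if it lies in an active node. The spanner is $H=\MST(G)\cup\bigcup_jH_j$, where $H_j$ consists of
\begin{enumerate}
\item[(i)] the surviving edges of $T_j$ and of the subtrees merged in step~3;
\item[(ii)] the surviving edges of weight at most $r_j$ inserted since the last rebuild;
\item[(iii)] the edges of the current quotient $G/A_j$ that weigh at most $r_j$ and join two active clusters.
\end{enumerate}
By downward induction on $j$, the graph $H$ contains every $A_j$ and $B_j$.

\begin{lemma}\label{lem:levels}
The following hold after every update.
\begin{enumerate}
\item[(a)] $|M(r_j)-2^jr_j|\le2^jr_j/8$ and $\sum_{i\ge j}u_ir_i\le2M(r_j)$. Also $r_0=\mst(G)$.
\item[(b)] $r_j\ge\frac32r_{j+1}$, and the labels of $B_j$ are at most $161r_j$.
\item[(c)] $D(B_j)\ge D(B_{j+q})+\gamma_j-O(u_jr_j)$.
\item[(d)] $A_j$ has $O(2^j/\eps)$ clusters.
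\end{enumerate}
In particular, Lemmas~\ref{lem:coarsen} and~\ref{lem:merge} apply in \textsc{Rebuild}, the latter with $7\le\kappa=O(1/\eps)$.
\end{lemma}
\begin{proof}
We use downward induction on $j$.

(a) At the rebuild $M(r_j)=2^jr_j$, and $M(r_j)$ has since changed by at most $u_jr_j\le2^jr_j/L$. Hence $u_ir_i\le2M(r_i)/L$, and there are at most $L$ levels. Level $0$ is rebuilt after every update.

(b) At the rebuild, $M(\frac32r_{j+1})\ge\frac78\,2^{j+1}r_{j+1}\ge2^j\cdot\frac32r_{j+1}$. The labels of $B_{j+q}$ are at most $161r_{j+q}\le\rho_j$, by the choice of $q$. The new labels are bounded by Lemmas~\ref{lem:coarsen} and~\ref{lem:merge}.

(c) At the rebuild this holds without the error term, by Lemmas~\ref{lem:gain} and~\ref{lem:coarsen}. Neither clustering has been rebuilt since, so Lemma~\ref{lem:robust} bounds the error.

(d) Each update adds at most one cluster, so consider the rebuild. Suppose $s:=r_{j+1}>0$. By (a) and (c) for the levels above $j$, we have $D(A_j)\ge D(B_{j+q})\ge-O(M(s))$. By Lemma~\ref{lem:robust},
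\[
\sum_x(\phi(x)+\min\{p(x),s\})=O(M(s))=O(2^js).
\]
Every non-root term exceeds $\rho_j=\eps s/7$, which gives the bound. If $r_{j+1}=0$, then all labels are zero and every non-root node has a parent edge of positive weight. But $r_{j+1}=0$ means that $\MST(G)$ has $O(2^j)$ such edges.
\end{proof}

\subsection{Stretch and lightness}
\begin{lemma}\label{lem:stretch}
$H$ is a $(1+\eps)$-spanner of $G$.
\end{lemma}
\begin{proof}
It suffices to consider one edge $e=uv$. If $w(e)=0$ or $w(e)>r_0$, then $\MST(G)$ joins $u$ and $v$ with weight at most $w(e)$. Otherwise $r_{j+1}<w(e)\le r_j$ for some $j$, and then $7\rho_j\le\eps w(e)$. By (ii), we may assume that $e$ was present when level $j$ was built.

If $u$ and $v$ lie in one current cluster of $A_j$, then $\delta_H(u,v)\le3\rho_j$. If they lie in two active clusters, then (iii) gives $\delta_H(u,v)\le w(e)+6\rho_j$.

In the remaining case, one of the nodes $x\ni u$ and $y\ni v$ is inactive. An inactive node has never been split, so $x\ne y$. At the rebuild, the edge $xy$ of $\Gamma$ weighed at most $w(e)$ and was covered. No edge of the covering path or of the clusters on it has been deleted, since that would have activated both $x$ and $y$. All these edges are in $H$, so $\delta_H(u,v)\le w(e)+7\rho_j$.
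\end{proof}

\begin{lemma}\label{lem:light}
$w(H)=O(\sigma\eps^{-2}\log\frac1\eps)\cdot\mst(G)$.
\end{lemma}
\begin{proof}
Every edge of $H_j$ weighs at most $r_j$. An update removes at most one edge from $\MST(G)$, so at most $u_j$ surviving edges of $T_j$ are outside the current $\MST(G)$. These edges and those of type (ii) weigh $O(\sum_ju_jr_j)=O(\mst(G))$ over all levels. The quotient $G/A_j$ is a minor of $G$, so type (iii) contributes at most $\sigma$ edges per active cluster.

\medskip\noindent\textbf{Narrow levels.} A repair creates $O(1/\eps)$ active clusters. By Lemma~\ref{lem:merge}, the remaining edges of $H_j$ weigh
\[
O\big(\sigma\eps^{-2}\gamma_j+\sigma\eps^{-1}r_j(b_j+u_j)\big).
\]
Sum Lemma~\ref{lem:levels}(c) over each residue class modulo $q$. Since $D\le\mst(G)$, this gives $\sum_j\gamma_j=O(q)\cdot\mst(G)$. Next, $b_j\le1+u_j+|\{e\in\MST(G):w(e)>r_j\}|$. The thresholds decrease geometrically from $\mst(G)$, so $\sum_jr_jb_j=O(\mst(G))$.

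\medskip\noindent\textbf{Wide levels.} By Lemma~\ref{lem:levels}(d), the remaining edges weigh $O(\sigma2^jr_j/\eps)$. Since $r_{j+1}\le r_j/4$, Lemma~\ref{lem:levels}(a) gives $M(r_j)-M(r_{j+1})\ge(\frac78-\frac9{16})2^jr_j$. The sum over wide levels telescopes to $O(\sigma/\eps)\cdot\mst(G)$.
\end{proof}

\subsection{General graphs}
An \emph{epoch} of a level is the time between two of its rebuilds.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Only (iii) changes. Divide the edges with weights in $(r_{j+1},r_j]$ into classes by powers of $1+\eps$. In each class, keep a maximal set of edges between active clusters that forms no cycle of at most $2k$ edges on the clusters.

With $N$ active clusters, a class keeps $O(N^{1+1/k})=O(n^{1/k}N)$ edges~\cite{ADDJS}. The weights of the classes form a geometric series, so Lemma~\ref{lem:light} holds with $\sigma=O(n^{1/k}/\eps)$. An edge $e$ between active clusters is spanned with weight at most $(2k-1)(1+\eps)w(e)+6k\rho_j$. The stretch bound follows after rescaling $\eps$.

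Splitting a cluster creates no cycle. So during an epoch we restore maximality only by adding edges, and a kept edge leaves only when it is deleted from $G$. An epoch of level $j$ thus makes $\eps^{-O(1)}2^jn^{1/k}\log\Phi$ changes and lasts at least $2^j/L$ updates. Summing over the levels gives the recourse.

For the lower bound, take a graph on $n-1$ vertices with girth at least $2k+2$ and $\Omega_k(n^{1+1/k})$ edges, each of weight $n^3$. Repeatedly insert and then delete a spanning star of unit-weight edges at the last vertex. Without the star, the spanner must contain every heavy edge. With the star, it can contain none.
\end{proof}

\section{Implementing Updates Quickly}\label{sec:fast}
We maintain $\MST(G)$ by~\cite{HLT}. Its weights are kept in a search tree with partial sums, from which $r_j$ is computed in $O(\log n)$ time. The main task is to maintain the quotients. For each residue modulo $q$, the clusterings form a chain $\cdots\subseteq B_{j+q}\subseteq A_j\subseteq B_j\subseteq\cdots$ that starts with a trivial clustering. By Lemma~\ref{lem:levels}(d), the quotients $G/B_{j+q}$, $G/A_j$ and $G/B_j$ always have size at most $N_j=\sigma\eps^{-O(1)}2^j$.

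\begin{lemma}\label{lem:quotient}
The quotients $G/A_j$ and $G/B_j$ can be built and maintained in time $O(N_j\log^2n)$ per epoch of level $j$.
\end{lemma}
\begin{proof}
Let $C$ be $A_j$ or $B_j$, and let $C^-$ precede it in its chain. Each edge of $G/C$ stores a heap of the edges of $G/C^-$ that it represents. We keep the forest $C$ in Euler-tour trees. There, one marked vertex of each cluster of $C^-$ carries that cluster's \emph{volume}, which is one plus its degree in $G/C^-$. The volume of a cluster of $C$ is the sum of these values.

At a rebuild, we construct the heaps and marks from $G/C^-$. We also replace the $O(N_j)$ edges of $C\setminus C^-$ in the Euler-tour trees of $C$ and of the $O(\log n)$ later clusterings, removing all old edges first. This takes $O(N_j\log^2n)$ time.

An update is processed along the chain. At $C$, we first copy the changes of $G/C^-$ into the heaps and volumes. If a cluster of $C^-$ has split, its two parts stay for now in one cluster of $C$. Each change costs $O(\log n)$, which we charge to the step that made it, and the net effect on $G/C$ is at most one edge. Next, if the deleted edge belongs to $C$, we cut it. The side of smaller volume becomes a new node of $G/C$. We list its clusters of $C^-$ and move their edges to new heaps. Per unit of volume, this takes $O(\log n)$ time and makes $O(1)$ changes to $G/C$.

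The clustering $C^-$ is not rebuilt during the epoch. Splitting one of its clusters lowers no volume in $C$, and deleting an edge removes at most two units. The total volume is always $O(N_j)$, so the total of all increases during the epoch is $O(N_j)$. Consider the potential $\sum\operatorname{vol}\cdot\log_2\operatorname{vol}$ over the clusters of $C$. A unit increase raises it by $O(\log n)$, and a cut lowers it by at least the smaller volume. Hence the smaller sides have total volume $O(N_j\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
Given the quotients, \textsc{Rebuild}$(j)$ takes $O(\eps^{-1}N_j\log n)$ time. Each cluster of $A_j$ points to the node containing it, so \textsc{Repair} takes $O(\eps^{-1}\log n)$ time. We maintain the edges of type (iii) by following the changes of $G/A_j$, and by scanning the edges of a cluster once when it becomes active. Each edge of $H$ keeps a count of the reasons for its presence.

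An epoch thus costs $\sigma\eps^{-O(1)}2^j\log^2n$ and lasts at least $2^j/L$ updates. Summing over the $J$ levels gives the update time. Lemmas~\ref{lem:stretch} and~\ref{lem:light} give the stretch and lightness.
\end{proof}

\section{Shrinking a TSP Instance}\label{sec:shrink}
Since the spanner is light, it is enough to approximate $\opt(H)$ within an additive error $O(\eta)\cdot w(H)$, for a small constant $\eta\le\frac18$. This section is static. Section~\ref{sec:tour} treats updates.

\subsection{Networks and reductions}
A \emph{network} $I$ is a connected multigraph, with loops allowed, whose edges we call \emph{links}. Each link $g$ has a length $\ell(g)\ge0$ and a cost function $c_g:\{0,1,2\}\to\mathbb R$ with $\max c_g-\min c_g\le2\ell(g)$. Distances refer to $\ell$. A \emph{tour} gives each link a multiplicity $x_g\in\{0,1,2\}$, so that all degrees are even and the links with $x_g>0$ connect all nodes. Its cost is $\sum_gc_g(x_g)$, and $\opt(I)$ is the least cost. A weighted graph is a network with $\ell=w$ and $c_g(x)=x\,w(g)$.

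A \emph{piece} is either a single loop, or the set of all links that meet a nonempty connected node set $U$, its \emph{interior}. The link ends outside the interior must be divided into one or two \emph{ports}, with all ends of a port at the same node. Two ports may lie at the same node. A single loop has one port.

To \emph{replace} a piece with one port, we remove its links and interior and record the least cost of a tour of the piece. To replace a piece $P$ with two ports, we substitute one link $g_P$ between them. Regard the ports as distinct nodes of $P$, and let $\ell(g_P)$ be their distance in $P$. Consider the multiplicities on $P$ for which every interior node has even degree and is connected to a port. Then
\begin{itemize}
\item $c_{g_P}(0)$ is the least cost with both ports even;
\item $c_{g_P}(1)$ is the least cost with both ports odd, in which case they are necessarily connected;
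\item $c_{g_P}(2)$ is the least cost with both ports even and connected.
\end{itemize}
Any such assignment can be turned into either of the last two kinds, at extra cost at most $2\ell(g_P)$, by choosing multiplicities in $\{1,2\}$ along a shortest path between the ports. As $c_{g_P}(0)\le c_{g_P}(2)$, this is a valid link.

A \emph{reduction} of $I$ contracts a set $S$ of links, and then replaces a family of link-disjoint pieces of $I/S$. Let $I'$ be the result. The \emph{drop} of the reduction is $\ell(I)-\ell(I')\ge0$. Its \emph{offset} is $\sum_{g\in S}\max c_g$ plus the recorded costs. The simple graph underlying $I'$ is a minor of the one underlying $I$.

\begin{lemma}\label{lem:offset}
$\opt(I)\le\opt(I')+\mathrm{offset}\le\opt(I)+2\ell(S)$. A tour of $I'$ lifts to a tour of $I$ whose cost is larger by at most the offset.
\end{lemma}
\begin{proof}
Replacement is exact, because the rest of a tour depends on a piece only through the parity of its ports and whether it connects them. A tour of $I$ restricts to a tour of $I/S$, and $c_g(x_g)\ge\max c_g-2\ell(g)$ for $g\in S$. Conversely, a tour of $I/S$ leaves an even number of odd nodes in each component of $S$. Give every link of $S$ multiplicity two, and then lower some multiplicities in a spanning forest of $S$ to one so as to fix the parities.
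\end{proof}

\subsection{Fat stars}
\begin{definition}
A set $X$ of nodes is a \emph{$\rho$-star} if its members are pairwise at distance greater than $\rho$, and every two members are joined by a path whose nodes are at distance greater than $\rho$ from all other members. Let $\lambda_I(\rho)$ be the largest size of a $\rho$-star. For $\mu\ge1$, let $\rho_I(\mu)$ be the least $\rho\ge0$ with $\lambda_I(\rho)\le\mu$.
\end{definition}
The function $\lambda_I$ is nonincreasing, and $\rho_I(\mu)$ is zero or a distance between two nodes.

\begin{lemma}\label{lem:mono}
If $I'$ is a reduction of $I$, then $\lambda_{I'}\le\lambda_I$.
\end{lemma}
\begin{proof}
Replacement preserves distances between the surviving nodes. A path of $I'$ lifts through the interiors of pieces, and a surviving node is at least as far from an interior as from the nearer port. So a $\rho$-star of $I'$ is a $\rho$-star of $I/S$. Undoing a contraction decreases no distance, and paths lift within the contracted sets. So one representative of each member gives a $\rho$-star of $I$.
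\end{proof}

The next lemma says that a graph cannot have large stars at many scales. It holds for all graphs, and its bounds tolerate updates.

\begin{lemma}\label{lem:sum}
There is an absolute integer constant $c_0$ with the following property. For every connected weighted graph $H$ there are numbers $s_0,s_1,\ldots\ge0$ with $\sum_j2^js_j=O(w(H))$, such that $\rho_{H'}(c_02^j)\le s_j$ for every connected graph $H'$ that differs from $H$ in at most $2^j$ edges.
\end{lemma}
\begin{proof}
If $2^j\ge n$ or $w(H)=0$, we can take $s_j=0$. Otherwise, fix a power of two $r_{\min}\le w(H)/n$, and consider the powers of two $r$ with $r_{\min}\le r\le w(H)$. For each, take the clustering of scale $r/2^{11}$, or the trivial one if there is no such scale. Coarsen it with $\rho=r/7$, and merge the subtrees of Lemma~\ref{lem:merge} to get the clustering of scale $r$. This is legal because $161/2^{11}<1/7$. By Lemma~\ref{lem:gain}, the gains over all scales sum to at most $11\mst(H)$.

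Let $k(r)$ be one plus the number of active nodes at scale $r$, plus the number of edges of $H$ heavier than $r$. Lemma~\ref{lem:merge} gives
\begin{equation}\label{eq:k}
\sum_r r\,k(r)=O(w(H)).
\end{equation}
We claim that $\lambda_{H'}(2r)\le8k(r)+9u$ whenever $H'$ differs from $H$ in at most $u$ edges.

In the regular clustering at scale $r$, \emph{mark} each node that is active, or contains an end of an edge heavier than $r$, or contains an end of a changed edge. At most $2k(r)+2u$ nodes are marked. In $H'$ their trees fall into at most $2k(r)+3u$ parts of diameter at most $3\rho$. Each part, and each unmarked node, holds at most one member of a $2r$-star. The unmarked nodes are plain, so they form paths of $F_r$ with marked nodes beyond both ends. As $F_r$ is a forest, there are fewer such paths than marked nodes. It remains to show that each path holds at most three members.

Suppose that members $v_1,v_2,v_3,v_4$ occur on one path in this order. Any path of $H'$ from $v_2$ to $v_4$ leaves the nodes strictly between those of $v_1$ and $v_3$. Say it does so by an edge $vv'$, with $v$ inside. This is an edge of $H$ of weight at most $r$, and the corresponding edge of $\Gamma$ is covered. The covering path reaches the node of $v_1$ or of $v_3$, and up to there it is intact in $H'$. So $v$ is within distance $2r$ of $v_1$ or $v_3$, contrary to the definition of a star. This proves the claim.

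By \eqref{eq:k}, at the largest scale $k(r)$ is at most an absolute integer constant $c_1$. Put $s_j=2r$, where $r$ is the smallest scale with $k(r)\le c_12^j$, and let $c_0=8c_1+9$. For each $r>r_{\min}$, all indices $j$ with $s_j=2r$ have $2^j<k(r/2)$, so together they contribute at most $4r\,k(r/2)$ to $\sum_j 2^js_j$. Those with $r=r_{\min}$ contribute at most $4nr_{\min}$. Now apply \eqref{eq:k}.
\end{proof}

\subsection{The reduction step}
\begin{lemma}\label{lem:reduce}
Let $I$ be a $K_h$-minor-free network with $m>\mu$ links, and let $\tau$ be its $\mu$-th largest link length. For some $K=O_h((m/\mu)^4)$, we can compute in time $2^{O(K)}m\log^2m$ two successive reductions with these properties.
\begin{enumerate}
\item[(a)] The final network has $O(\sigma\mu/\eta)$ links.
\item[(b)] Every piece has at most $K$ links and total length at most $K\tau$.
\item[(c)] Each reduction satisfies $\ell(S)\le8\eta\cdot\drop+O(\sigma\mu\,\rho_I(\mu)/\eta)$.
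\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Reserve} the $\mu$ longest links. They will be neither contracted nor put in pieces. Let $Z$ contain their ends and the fewer than $\mu$ nodes of degree above $2m/\mu$. By recursive use of~\cite{RW}, add at most $\mu$ further nodes so that each component of $I-Z$ has $O_h((m/\mu)^3)$ nodes. Then $|Z|\le4\mu$, and each component of $I-Z$ meets at most $K$ links.

\medskip\noindent\textbf{Cells.}
Given $\rho\ge0$, start with $Z$ as the set of \emph{centers}. While some node is farther than $2\rho$ from all centers, make it a center. The $2\rho$-ball of such a node lies in one component of $I-Z$, so this takes $O(Km\log m)$ time. A shortest-path forest rooted at the centers divides $I$ into trees of radius at most $2\rho$, called \emph{cells}. The cell of a center outside $Z$ contains its $\rho$-ball.

Let $Q$ be the simple graph of adjacencies between cells. A cell is a \emph{seed} if its center is in $Z$ or its degree in $Q$ is not two. Removing the seeds from $Q$ leaves disjoint paths. Call $\rho$ \emph{good} if the number of seeds plus the number of these paths is at most $120\mu$.

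We claim that every $\rho\ge\rho_I(\mu)$ is good. Let $T$ be a spanning tree of $Q$ with the largest number $k$ of leaves. The leaf centers outside $Z$ form a $\rho$-star, since a path of $T$ between two leaves avoids all other leaves. So $k\le5\mu$. Suppose that a cell $v$, and all cells within two steps of it in $T$, have degree two in $T$. Suppose also that $vv'\in Q\setminus T$, and let the $T$-path from $v$ to $v'$ begin with $v,v_1,v_2$. Exchange $vv'$ for $vv_1$ if $v'=v_2$, and for $v_1v_2$ otherwise. Either way the number of leaves grows, which is impossible. So every such $v$ has degree two in $Q$. These cells form fewer than $2k$ paths, and at most $10k$ cells remain. Hence there are at most $10k+4\mu$ seeds and $12k+4\mu$ paths, proving the claim.

Consider the candidates $0$ and $2^i\ell(g)$, for links $g$ and $0\le i\le\lceil\log_2m\rceil$. One of them lies in $[\rho_I(\mu),2\rho_I(\mu)]$. Binary search finds a good candidate that is the smallest candidate or whose predecessor is not good. Fix this $\rho$. It satisfies $\rho\le2\rho_I(\mu)$.

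\medskip\noindent\textbf{The first reduction.}
An edge of $Q$ is \emph{thick} if it represents more than $1/\eta$ unreserved links, and \emph{thin} otherwise. A cell is \emph{heavy} if it is not a seed and its tree has length above $\rho/\eta$. To \emph{pin} a node is to put its tree path to the center into $S$, which costs at most $2\rho$.

Start a walk from every seed along every incident edge of $Q$. There are $O(\sigma\mu)$ walks, because $\rho$ is good and $Q$ is a minor of $I$. A walk at cell $C$, facing the edge $CC'$, acts as follows.
\begin{itemize}
\item If $CC'$ is thin, it pins the ends in $C$ of the links of $CC'$ and stops.
\item If $CC'$ is thick, it \emph{crosses}: it puts the shortest unreserved link of $CC'$ into $S$, pins both ends, and moves to $C'$. If $C'$ is a seed, it stops. If $C'$ is heavy, it faces the other edge at $C'$. Otherwise it \emph{crushes} $C'$, putting the whole tree of $C'$ into $S$, and stops.
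\end{itemize}
Call a cell \emph{open} if it is a seed or a visited heavy cell. Each edge at an open cell $C$ is either crossed, or has all its link ends in $C$ pinned.

Let $Y$ be the set of nodes of $I/S$ that contain centers of seeds. Then $|Y|\le120\mu$. The set $Z$, the centers of all visited cells, and all links of $S$ are contracted into $Y$. A node contracted into $Y$ is contracted together with the center of its own cell. Each component $U$ of $I/S-Y$ lies in a component of $I-Z$. There are two cases.
\begin{itemize}
\item \textbf{$U$ meets an open cell.} A link leaving an unpinned, non-center node of an open cell stays in that cell or belongs to a crossed edge. It therefore leads to an open or crushed cell whose center lies in the same node of $Y$. So $U$ has just one neighbor.
\item \textbf{$U$ meets only unvisited cells.} Then it lies in a maximal path of unvisited cells. Each cell adjacent to this path is crushed, or has all its link ends toward the path pinned. So $U$ has at most two neighbors.
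\end{itemize}
Each $U$ is thus the interior of a piece, with one port per neighbor. We replace all these pieces, and all unreserved loops at $Y$. The new node set is $Y$.

Let $\Delta$ be the total length of the trees of visited heavy cells and of the unreserved links of crossed edges. Each of these links is contracted or lies in a piece with one port, so $\drop\ge\Delta$. If $a$ heavy cells are visited, then $a\rho\le\eta\Delta_1$, where $\Delta_1$ is the part of $\Delta$ that comes from their trees. At most $2a+O(\sigma\mu)$ edges are crossed. Each costs at most $4\rho$ plus an $\eta$ fraction of the length of its unreserved links. Stopping a walk costs at most $2\rho/\eta$. Hence
\[
\ell(S)\le8a\rho+\eta(\Delta-\Delta_1)+O(\sigma\mu\rho/\eta)\le8\eta\cdot\drop+O(\sigma\mu\rho/\eta).
\]

\noindent\textbf{The second reduction.}
While two distinct nodes are joined by more than $1/\eta$ unreserved links, contract the shortest of them, turning the others into loops. Then replace all unreserved loops. Here $\ell(S)\le\eta\cdot\drop$, and at most $\sigma|Y|/\eta+\mu$ links remain. Merging smaller adjacency lists into larger ones takes $O(m\log^2m)$ time.

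Unreserved links have length at most $\tau$ in the first reduction and at most $K\tau$ in the second, which gives (b). The costs of the pieces are found by exhaustive search.
\end{proof}

\section{Maintaining the Tour}\label{sec:tour}
Let $H$ be a connected $K_h$-minor-free graph undergoing edge updates. We maintain networks $H=I_0,I_1,\ldots,I_d$, where $d=O(\log n)$. Each $I_i$ is a reduction of $I_{i-1}$ with contracted set $S_i$, and we call this reduction \emph{layer} $i$. We first show how to keep the layers valid, and then when to rebuild them.

\subsection{Insertion and deletion}
Every link end is represented by a vertex of $H$. A link $g_P$ takes one such vertex from each port of $P$. The \emph{classes} of layer $i$ are the components of $(V(H),S_1\cup\dots\cup S_i)$. The nodes of $I_{i-1}/S_i$ are the classes that are not interior to a piece of an earlier layer.

In each piece, we join the link ends at each interior node, and those of each port, by a path of auxiliary edges called \emph{ties}. A piece stays \emph{valid} as long as
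\begin{itemize}
\item its links exist, and each of its ties lies within a class;
\item its interior nodes are not merged with other nodes and receive no other links.
\end{itemize}
Its cost function then remains correct. Recall that its two ports are allowed to merge.

\medskip\noindent\textsc{Dissolve}$(P)$, for a piece $P$ of layer $i$: If $g_P$ exists and lies in a piece $P'$ of a later layer, first call \textsc{Dissolve}$(P')$. Then discard $P$, remove $g_P$ everywhere, and add the links of $P$ to $S_i$.

\medskip
This keeps all other pieces valid. If $P$ has one port, its interior is absorbed by that port and nothing else changes. Otherwise, after the recursive call, $g_P$ lies in some $S_{i'}$ or survives to $I_d$. The effect is to contract $g_P$ in the networks that contain it. Its ends are not interior in any layer that it passes through, and from layer $i'$ on they were already merged. One call dissolves at most one piece per layer and removes at most one link from each network. It does not affect layers before $i$.

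\paragraph{Inserting an edge $uv$.}
For $i=1,\ldots,d$, if the class of $u$ or of $v$ is interior to a piece of layer $i$, dissolve that piece. Then add $uv$ to all the networks.

\paragraph{Deleting an edge $e$.}
If $e$ lies in a piece, dissolve the piece. Now $e$ either survives to $I_d$, in which case we simply remove it, or lies in some $S_{i_0}$. In the latter case, for $i=i_0,\ldots,d$, test whether removing $e$ from $S_1\cup\dots\cup S_i$ would separate the ends of some tie of layer $i$. If so, dissolve the piece $P$ of one such tie. Finally, remove $e$.

\begin{lemma}\label{lem:valid}
Both procedures keep all pieces valid. One update dissolves at most $2d$ pieces of each layer and removes at most $3d$ links from each network.
\end{lemma}
\begin{proof}
An insertion attaches the new link only to nodes that are not interior. For a deletion, we show that one dissolution at layer $i$ protects all ties of that layer. Removing $e$ splits a single class $x$.

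If $x$ is interior to $P$, then no other piece of the layer has a tie in $x$. Otherwise $x$ is the node of a port, and $P$ has link ends in both parts of $x$. Then $P$ connects these parts without using $e$: either it is a single link between them, or it connects them through its interior, whose classes are not split. So once the links of $P$ are in $S_i$, removing $e$ splits no class of layer $i$.

Later dissolutions leave layer $i$ unchanged. An interior class cannot shed a part that has no link ends, because the networks remain connected. Each update makes at most $2d$ calls to \textsc{Dissolve}, which gives the counts.
\end{proof}

For each layer $i$, we keep a minimum spanning forest~\cite{HLT} of the graph in which the links of $S_1\cup\dots\cup S_i$ have weight zero and the ties of layer $i$ have weight one. When all pieces are valid, the trees of this forest are the classes. To perform the test above, we delete $e$, see whether a tie enters the forest, and reinsert $e$. One marked vertex in each interior class points to its piece. Adding or removing one link or tie costs $O(d\log^4n)$ amortized time over all layers.

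\subsection{Rebuilding and the total error}
Let $R=\lceil\sigma/\eta^2\rceil$. We run $R$ independent copies of the structure, one for each residue $o$ modulo $R$. Copy $o$ has a \emph{stage} for each $j\ge0$ with $j\equiv o\pmod R$ and $2^j\le\sigma n$, in decreasing order of $j$. Stage $j$ consists of two layers. It is built by applying Lemma~\ref{lem:reduce} with $\mu_j=c_02^j$ to the current output of the preceding stage, or to $H$ if it is the first. If that input has at most $\mu_j$ links, the stage does nothing.

Stage $j$ is rebuilt after every $\max\{1,2^j/L'\}$ updates, where $L'$ is the least power of two with $L'\ge Kd^2/\eta$. As before, this also rebuilds all later stages. The number $u_j$ of updates since the last rebuild is at most $2^j/L'$.

An update adds at most one link to each network. So the input of stage $j$ always has $O(\sigma2^{j+R}/\eta)$ links, and we can fix one value $K=O_{h,\eta}(1)$ for all stages. The last network has $O(\sigma2^R/\eta)$ links, and we solve it by exhaustive search after each update. The \emph{value} of a copy is $\opt(I_d)$ plus the sum of its offsets. By Lemma~\ref{lem:offset}, it lies between $\opt(H)$ and $\opt(H)+2\sum_i\ell(S_i)$.

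\begin{lemma}\label{lem:error}
At all times, some copy has $\sum_i\ell(S_i)=O(\eta)\cdot w(H)$.
\end{lemma}
\begin{proof}
Let $s_j$ be the numbers of Lemma~\ref{lem:sum} for the current graph $H$. Consider a layer $i$ of a stage $j$ that did something when it was built. Define
\[
\xi_i=\ell(S_i)-8\eta\big(\ell(I_{i-1})-\ell(I_i)\big).
\]
When the stage was built, its input $I$ was obtained by reductions from the graph $H'$ of that time, which differs from $H$ in at most $2^j$ edges. Lemmas~\ref{lem:mono} and~\ref{lem:sum} give $\rho_I(\mu_j)\le\rho_{H'}(\mu_j)\le s_j$. By Lemma~\ref{lem:reduce}(c), at that time $\xi_i=O(\sigma2^js_j/\eta)$.

Since then, links that pass through the layer have not affected $\xi_i$. Removing a link from $S_i$ lowers $\ell(S_i)$ and the drop by the same amount, so it does not increase $\xi_i$. Dissolving a piece increases $\xi_i$ by at most $K\tau$, where $\tau$ is as in Lemma~\ref{lem:reduce}. By Lemma~\ref{lem:valid}, the total increase is at most $2du_jK\tau$.

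At most $3du_j\le\mu_j/2$ of the reserved links have left the input of the stage. The current input has total length at most $w(H)$, so $\tau\le2w(H)/\mu_j$. The increase is therefore at most $4dKw(H)/L'\le4\eta\,w(H)/d$.

The current drops of all layers telescope to at most $w(H)$. So in copy $o$,
\[
\sum_i\ell(S_i)\le12\eta\,w(H)+O(\sigma/\eta)\sum_{j\equiv o}2^js_j .
\]
By Lemma~\ref{lem:sum}, for some $o$ the last sum is $O(w(H)/R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
Maintain the spanner $H$ of Theorem~\ref{thm:spanner}, and let $\Lambda$ be its lightness bound. Pass its changes to the structure above with $\eta=\min\{\frac18,\eps/\Lambda\}$, insertions first. Every intermediate graph is then connected and $K_h$-minor-free. Report the least value of a copy, or infinity if the original graph is disconnected. When it is connected, the vertex added in Section~\ref{sec:clusters} is a leaf on a zero-weight edge and does not affect the optimum.

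We have $\opt(G)\le\opt(H)\le(1+\eps)\opt(G)$ and $w(H)\le\Lambda\opt(G)$. By Lemma~\ref{lem:error}, the reported value lies between $\opt(G)$ and $(1+O(\eps))\opt(G)$, and we rescale $\eps$. To output a tour, lift an optimal tour of $I_d$ through the layers by Lemma~\ref{lem:offset}.

For the running time, treat $h$ and $\eps$ as constants. Rebuilding stage $j$ takes $O(2^j\log^2n)$ time and creates $O(2^j)$ links and ties. Per update of $H$, this amounts to $O(L')=O(\log^2n)$ links and ties in each of $O(\log n)$ stages. Dissolutions and tests account for $O(d^2)$ more. Each costs $O(\log^5n)$, so an update of $H$ takes $O(\log^8n)$ amortized time. By Theorem~\ref{thm:spanner}, an update of $G$ causes $O(\log^4n)$ amortized updates of $H$.
\end{proof}

\section{Conclusion and Open Questions}
In minor-free graphs, both a light spanner and a $(1+\eps)$-approximation for TSP can be maintained in polylogarithmic time per edge update. Three questions remain. Can the amortized bounds be made worst-case? Can the constant in Theorem~\ref{thm:tsp}, which is doubly exponential in a polynomial of $1/\eps$, be made singly exponential as in the static schemes? Finally, Theorem~\ref{thm:general} bounds only the recourse: what update time is needed for that trade-off in general graphs?

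\end{document}
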